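\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The nef cone in families of Calabi--Yau fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

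\begin{abstract}
We prove that, in a smooth projective family of Calabi--Yau manifolds of dimension at most four, the nef cone jumps only along finitely many divisors of the base. The cone conjecture is not assumed. The main geometric step extends Wilson's theorem to dimension four: a small contraction of a Calabi--Yau fourfold which deforms to an isomorphism contracts a smooth plane with normal bundle $\Omega^1_{\PP^2}$. Finiteness then follows from a form of the Cattani--Deligne--Kaplan theorem which is uniform in the polarisation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ampleness of a single line bundle is a Zariski open condition. The nef cone involves infinitely many line bundles, so in a family it is a priori constant only away from a countable union of subvarieties of the base. This paper is about the following problem.

\begin{question}\label{q}
In a smooth projective family of Calabi--Yau manifolds, is the nef cone locally constant over a dense Zariski open subset of the base?
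\end{question}

Our Calabi--Yau manifolds have $H^2(\OO)=0$, so their nef cones can be compared by parallel transport. The points where the cone is smaller than that of a very general fibre form the \emph{jumping locus} (cf.\ Definition \ref{jump}).

For Fano manifolds the nef cone does not jump at all \cite{Wis91,Wis09}, and for families of Fano type it is constant over a Zariski open set \cite{HX,CLZ}. These cones are polyhedral, so only finitely many conditions are involved. For blow-ups of the plane, on the other hand, countably many conditions are really needed \cite{Les}.

The Calabi--Yau case was first studied by Wilson \cite{Wil}. He showed that the K\"ahler cone of a threefold can jump only in the presence of a surface ruled over an elliptic curve, which confines the jumping locus to a countable union of subvarieties. Over a curve, the finiteness of this union is predicted by Kawamata's relative cone conjecture \cite{Kaw97}. The corresponding finiteness for hyperk\"ahler manifolds rests on the boundedness of walls, proved in \cite{AV} by ergodic theory.

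Our main result answers Question \ref{q} up to dimension four.

\begin{theorem}\label{main}
Let $f\colon\X\to T$ be a smooth projective family of Calabi--Yau manifolds of dimension at most four over a smooth variety. Then the jumping locus of $f$ is a finite, possibly empty, union of divisors of $T$.
\end{theorem}

A jump is always caused by an elementary contraction which deforms to an isomorphism. We call it a \emph{vanishing contraction}. On a threefold it is divisorial. From dimension four onwards it can be small, and most of our work goes into this case.

\begin{theorem}\label{mukai}
Every small vanishing contraction of a Calabi--Yau fourfold contracts a \emph{Mukai plane}, that is, a smooth surface $P\cong\PP^2$ with normal bundle $\Omega^1_P$.
\end{theorem}

\begin{remark}
Mukai planes do cause jumps. If $S$ is an Enriques surface, the universal cover of the Hilbert scheme $S^{[2]}$ is a Calabi--Yau fourfold \cite{OS}. For a smooth rational curve $Z\subset S$, the plane $Z^{[2]}$ lifts to two Mukai planes. Their lines have negative degree on some classes which become ample when $S$ is deformed to a general Enriques surface.
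\end{remark}

Theorem \ref{mukai} is the Calabi--Yau counterpart of the theorem of Wierzba and Wi\'sniewski on symplectic fourfolds \cite{WW}. As in their work, a count of rational curves shows that the exceptional surfaces are normalised by $\PP^2$. They then use the symplectic form to prove smoothness and to find the normal bundle, and here there is no such form. We use a subadjunction argument to reduce to two surfaces, the plane and a plane with a cuspidal line. We then study the dualising sheaf of the scheme of lines in the total space of the deformation.

Two parts of the argument work in every dimension (cf.\ Propositions \ref{purity} and \ref{divisorial}).

\begin{theorem}\label{alldim}
Let $f\colon\X\to T$ be a smooth projective family of Calabi--Yau manifolds over a smooth variety.
\begin{itemize}
\item \textbf{Purity:} The jumping locus is a union of divisors.
\item \textbf{Divisorial jumps:} The points whose fibre has a divisorial vanishing contraction are not Zariski dense in $T$.
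\end{itemize}
\end{theorem}

To obtain finiteness, we attach to a vanishing contraction an integral Hodge endomorphism of the middle cohomology which does not deform. Its norm is bounded, but only with respect to a polarisation which depends on the contraction. Theorem \ref{criterion} removes this dependence by passing to invariants, after which the algebraicity of Hodge loci \cite{CDK} applies.

\begin{corollary}\label{cor}
\hfill
\begin{itemize}
\item In the situation of Theorem \ref{main}, $T$ is a finite union of locally closed subvarieties over each of which the nef cone is locally constant.
\item Every Calabi--Yau manifold of dimension at most four has a deformation which is defined over $\overline\Q$ and has the same nef cone.
\end{itemize}
\end{corollary}

We do not settle Question \ref{q} in dimension five or more. By Theorem \ref{alldim}, only small vanishing contractions remain to be understood there.

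\section*{Notation}

We work over $\C$, and varieties are irreducible and quasi-projective. A \emph{Calabi--Yau manifold} is a smooth projective variety $X$ of dimension $n\ge3$ with $\omega_X\cong\OO_X$ and $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. In particular $N^1(X)_\R=H^2(X,\R)$. We refer to \cite{KM} for the minimal model program and to \cite{Kol} for rational curves. Throughout, $f\colon\X\to T$ is a smooth projective morphism onto a smooth variety, whose fibres $X_t$ are Calabi--Yau manifolds of dimension $n$, and $H$ is a fixed $f$-ample line bundle.

\section{Preliminary results}

\subsection{Monodromy and the generic ample cone}

The monodromy group acting on $H^2(X_t,\Q)$ preserves a lattice, the class $H$, and a definite form on the primitive classes. Hence it is finite. Our statements are unaffected by a finite \'etale base change, so we assume that this group is trivial and identify all the spaces $H^2(X_t,\R)$. By Deligne's invariant cycle theorem and the Lefschetz theorem on $(1,1)$-classes, every rational class is then the restriction of a $\Q$-line bundle on $\X$.

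Set $\mathcal A=\bigcup_t\Amp(X_t)$. Since ampleness is Zariski open, $\mathcal A$ is the ample cone of a very general fibre.

\begin{definition}\label{jump}
The \emph{jumping locus} is $J=\{t\in T\mid \Amp(X_t)\neq\mathcal A\}$. A \emph{vanishing contraction} of $X_t$ is a birational contraction $\pi\colon X_t\to Y$ of relative Picard number one defined by a rational class $L\in\mathcal A$.
\end{definition}

A fibre $X_t$ has a vanishing contraction if and only if $t\in J$. Indeed, if $t\in J$, the open cone $\mathcal A$ meets the boundary of $\Amp(X_t)$. Classes in $\mathcal A$ have positive top self-intersection, so these boundary points are nef and big. Near such a point the nef cone is rational polyhedral, by the cone theorem. Thus $\mathcal A$ contains a rational class in the relative interior of a facet, and this class is semiample. The converse is clear.

Given a vanishing contraction $\pi$ of $X=X_t$, we fix a smooth affine curve $C\subset T$ through $t$ such that $L$ is ample on the fibres over $C\setminus\{t\}$. We let $\X_C=f^{-1}(C)$. After shrinking $C$, the canonical bundle of $\X_C$ is trivial and the ideal of $t$ is generated by a function $s$. By the relative base point free theorem, $L$ defines a contraction
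\[
\Pi\colon\X_C\to\mathcal Y .
\]
By Kawamata--Viehweg vanishing it restricts to $\pi$ over $t$. We have $\Exc(\Pi)=\Exc(\pi)$.

\subsection{Rational curves and vanishing contractions}

The use of hard Lefschetz in the next lemma goes back to \cite{Wis91}; see also \cite{dCM}. The gain of one parameter for a curve which does not deform is an idea of Ran \cite{Ran}, used in the same way in \cite{WW}.

\begin{lemma}\label{basic}
Let $\pi\colon X\to Y$ be a vanishing contraction.
\begin{enumerate}
\item The map $\pi$ is semismall: if $E\subset X$ is a subvariety of codimension $k$, the general fibre of $E\to\pi(E)$ has dimension at most $k$.
\item Let $g\colon\PP^1\to X$ be a non-constant map contracted by $\pi$, and let $\mathcal H$ be the analytic germ of $\Hom(\PP^1,\X_C)$ at $g$. Every map in $\mathcal H$ is contracted by $\Pi$, and so has image in $\Exc(\pi)$. Every component of $\mathcal H$ has dimension at least $n+1$, and $\mathcal H$ is not disconnected by a closed analytic subset of dimension less than $n$.
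\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $2k<n$. The class $L$ is ample on some fibre, so it satisfies hard Lefschetz on $H^*(X,\Q)$. Hence $L^{n-2k}\cdot[E]\neq0$, which gives $\dim\pi(E)\ge n-2k$.

(2) The maps in $\mathcal H$ land in fibres over $C$ and have $L$-degree zero. The germ $\mathcal H$ is cut out by $h^1(g^*T_{\X_C})$ equations in a smooth germ of dimension $h^0(g^*T_{\X_C})$, and $\chi(g^*T_{\X_C})=n+1$. The last assertion is Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA}.
\end{proof}

\begin{proposition}\label{surfaces}
If $n=3$, every vanishing contraction is divisorial. If $n=4$ and $\pi$ is a small vanishing contraction, every component of $\Exc(\pi)$ is a surface which is contracted to a point and whose normalisation is $\PP^2$.
\end{proposition}

\begin{proof}
Let $E$ be a component of $\Exc(\pi)$, of codimension $k$. It is covered by contracted rational curves \cite{Kaw91}. Choose a maximal covering family of such curves of minimal $H$-degree. By Lemma \ref{basic} it has dimension at least $n-2$. The members through a very general point of $E$ form an unsplit family of dimension at least $(n-2)+1-(n-k)=k-1$. By bend-and-break they sweep out a variety of dimension at least $k$ inside a fibre of $\pi$. In particular $2k\le n$.

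So a small vanishing contraction needs $n\ge4$. If $n=4$, then $k=2$ and the curves through one general point sweep out $E$. By the main theorem of \cite{CMSB}, a normal projective variety with a maximal family of rational curves which is unsplit at a general point and connects two general points is a projective space. We apply this to the normalisation of $E$.
\end{proof}

\begin{proposition}\label{purity}
Every point of $J$ lies on a divisor of $T$ contained in $J$.
\end{proposition}

\begin{proof}
Let $L$ define a vanishing contraction $\pi$ of $X_t$, and let $J_L\subset J$ be the proper closed subset of $T$ where $L$ is not ample. Let $g$ parametrise a contracted rational curve of minimal $H$-degree.

A component of $\Hom(\PP^1,X_t)$ through $g$ gives an unsplit family of curves, sweeping out a subvariety of some codimension $k$. By Lemma \ref{basic}(1) and bend-and-break, the members through a general point of this subvariety depend on at most $k-1$ parameters. So the family has dimension at most $n-2$, and $\dim_g\Hom(\PP^1,X_t)\le n+1$.

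On the other hand $\dim_g\Hom(\PP^1,\X)\ge n+\dim T$, and the maps near $g$ land in fibres over $J_L$. Therefore $\dim_tJ_L\ge\dim T-1$.
\end{proof}

\section{A criterion for algebraicity}

\subsection{The general criterion}

Let $V$ be the variation of Hodge structure $R^nf_*\Z$ modulo torsion. For a rational class $L\in\mathcal A$, the cup product and the Lefschetz decomposition of $L$ define, with the usual signs, a flat nondegenerate form $Q_L$ on $V_\Q$. It is a polarisation where $L$ is ample, hence on all of $T$ by continuity. We write $\dagger$ for the $Q_L$-adjoint and $\|\cdot\|_L$ for the induced Hodge norms. A Hodge endomorphism $\Gamma$ has $\|\Gamma\|_L^2=\tr(\Gamma\Gamma^\dagger)$.

A Hodge class at $t$ is \emph{persistent} if its parallel transport is a Hodge class on a neighbourhood of $t$. By \cite[Theorem 1.1]{CDK}, in a polarised integral variation the Hodge classes of bounded norm form an algebraic variety which is finite over $T$. Hence the points carrying a non-persistent Hodge class of bounded norm are not Zariski dense. We need a version in which the polarisation varies with the point.

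\begin{theorem}\label{criterion}
Fix $b>0$. Consider the points $t\in T$ for which there are a rational class $L\in\mathcal A$ and a non-persistent Hodge endomorphism $\Gamma$ of $V_t$ such that $\Gamma$ and $\Gamma^\dagger$ are integral and $\tr(\Gamma\Gamma^\dagger)\le b$. These points are not Zariski dense in $T$.
\end{theorem}

\begin{proof}
The persistent endomorphisms form a subvariation of type $(0,0)$ of $\End(V_\Q)$, which has finite monodromy. After a finite \'etale base change it is a constant $\Q$-algebra $R$. It is stable under $\dagger$ for every $L$. So $R$ is semisimple and the form $\tr(xy)$ is nondegenerate on $R$. Let $\mathcal E$ be the orthogonal complement of $R$ in $\End(V_\Q)$ for this form. It is a subvariation with no nonzero persistent class. It is stable under conjugation by $R^\times$ and under every $\dagger$, and it is orthogonal to $R$ for every Hodge norm $\|\cdot\|_L$.

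The reductive $\Q$-group $G=R^\times$ acts on $\mathcal E\otimes\mathcal E$ by diagonal conjugation. Let $\rho$ be the equivariant projection onto the invariants. It is a $\Q$-linear combination of operators from $G(\Q)$, hence a morphism of variations. Since $G(\R)$ is stable under adjoints, $\rho$ is an orthogonal projection for every norm $\|\cdot\|_L$.

Let $t,L,\Gamma$ be as in the statement, and let $\Gamma_0\neq0$ be the component of $\Gamma$ in $\mathcal E_t$. Put
\[
\tau=\rho(\Gamma_0\otimes\Gamma_0^\dagger).
\]
This is a Hodge class, it lies in a flat lattice which does not depend on $L$ or $\Gamma$, and $\|\tau\|_L\le b$.

Write $Q_L(x,y)=Q_H(ax,y)$. Then $a\in R$ is self-adjoint and positive for the Hodge metric of $H$, so it has a positive square root $a^{1/2}\in G(\R)$. This element carries $\|\cdot\|_L$ to $\|\cdot\|_H$ and fixes $\tau$. Therefore
\[
\|\tau\|_H=\|\tau\|_L\le b .
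\]

It remains to see that $\tau$ is not persistent. Using the trace form, view $\tau$ as an endomorphism of $\mathcal E_t$. The projection $\rho$ preserves traces, so $\tau$ has trace $\tr(\Gamma_0\Gamma_0^\dagger)>0$. The image of $\tau$ is thus nonzero. It lies in the span of the $G(\Q)$-conjugates of $\Gamma_0$, so it has type $(0,0)$. If $\tau$ were persistent, this image would extend near $t$ to a subvariation of $\mathcal E$ of type $(0,0)$, which is impossible. We conclude by \cite{CDK}, applied to $\mathcal E\otimes\mathcal E$ with the polarisation given by $H$.
\end{proof}

\subsection{Divisorial contractions}

The following construction is modelled on Markman's monodromy reflections for holomorphic symplectic manifolds \cite{Mar}.

\begin{proposition}\label{divisorial}
The points $t\in T$ such that $X_t$ has a divisorial vanishing contraction are not Zariski dense.
\end{proposition}

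\begin{proof}
Let $\pi\colon X\to Y$ be such a contraction, with exceptional prime divisor $E$. As $X$ is smooth, $E$ is the only exceptional divisor over $Y$ with discrepancy zero. Let $D$ be a line bundle on $\X_C$ with $D|_X\cong\OO_X(eE)$ for some $e>0$. The contraction $\Pi$ is small and $-D$ is $\Pi$-ample. Let $\psi\colon\X_C\dashrightarrow\X^+$ be its flop \cite{BCHM}, so that the transform $D^+$ is ample over $\mathcal Y$.

We claim that the fibre $X^+$ of $\X^+$ over $t$ is isomorphic to $X$ over $Y$. The pair $(\X^+,X^+)$ is plt, so $X^+$ is normal, and $X^+\to Y$ is birational and crepant. It is not an isomorphism, because $\Pi_*D$ is not $\Q$-Cartier. The restriction $D^+|_{X^+}$ is ample over $Y$ and trivial over $Y\setminus\pi(E)$. By the negativity lemma it is $\Q$-linearly equivalent to a negative multiple of the only possible exceptional divisor, namely $E$. Hence $X^+\cong\Proj_Y\bigoplus_m\pi_*\OO_X(-mE)=X$.

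Thus $\X_C$ and $\X^+$ are two smooth deformations of $X$ which agree for $s\ne0$. Parallel transport out along $\X_C$ and back along $\X^+$ gives an automorphism $r$ of the ring $H^*(X,\Z)$. It fixes $L$ and sends $[E]$ to a negative multiple of $[E]$. If $F^\bullet(s)$ is the period map of $\X_C$ on a small disc, that of $\X^+$ is $rF^\bullet(s)$. Letting $s\to0$, we see that $r$ is a Hodge automorphism of $V_t$. It preserves $Q_L$, so $r^\dagger=r^{-1}$ is integral and $\tr(rr^\dagger)=b_n(X)$. By Theorem \ref{criterion}, it suffices to show that $r$ is not persistent.

Suppose it is. Then the two deformations have the same period map. By the local Torelli theorem, over a small disc there is an isomorphism $\varphi\colon\X_C\to\X^+$ of deformations of $X$. Put $h=\varphi^{-1}\circ\psi$. For $s\ne0$ it restricts to an automorphism $h_s$ of the fibre, which acts on cohomology by $r$ and so fixes the ample class $L$. A Calabi--Yau manifold has no nonzero vector fields, so $h_s$ has finite order. One order works for uncountably many $s$, hence $h$ has finite order.

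Near a point of $X\setminus E$, the map $h$ is biholomorphic, fixes $X$ pointwise and preserves $s$. Its differential there is unipotent and of finite order, hence trivial. A map of finite order with trivial differential at a fixed point is the identity. This contradicts $r[E]\neq[E]$.
\end{proof}

\subsection{Mukai planes}

\begin{proposition}\label{planes}
Let $n=4$. The points $t\in T$ such that a vanishing contraction of $X_t$ contracts a Mukai plane are not Zariski dense.
\end{proposition}

\begin{proof}
Let $P\subset X$ be such a plane, with normal bundle $N$. Then $L\cdot[P]=0$, so $[P]$ is primitive for $L$, and $[P]^2=c_2(N)=3$. The integral Hodge endomorphism $\Gamma(x)=(x\cdot[P])[P]$ is therefore self-adjoint for $Q_L$, with $\tr(\Gamma^2)=9$. Let $\Omega$ generate the relative canonical bundle of $\X_C\to C$. If $\Gamma$ were persistent, the period $\int_{[P]}\Omega_s$ would vanish identically. By Theorem \ref{criterion}, it is enough to show that it does not.

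The plane does not deform to nearby fibres, on which $L$ is ample. Let $m\ge1$ be maximal such that $P$ extends to a subscheme of $\X_C$ which is flat over $\C[s]/(s^m)$. Choose local coordinates $(z_1,z_2,w_1,w_2,s)$ in which this subscheme has ideal $(w_1,w_2,s^m)$. The substitutions $w_i=s^mw_i'$ glue to a manifold $\mathcal B\to\X_C$, smooth over $C$. Its fibre $B$ over $t$ is an $N$-torsor on $P$. The class $o\in H^1(P,N)$ of this torsor is the obstruction to extending the subscheme one step further, so $o\neq0$.

Locally $\Omega=u\,dz_1\,dz_2\,dw_1\,dw_2$ with $u$ a unit. So $s^{-2m}\Omega$ is a regular relative form on $\mathcal B$, and it restricts to $u(z,0,0)\,dz_1\,dz_2\,dw'_1\,dw'_2$ on $B$. Choose a $C^\infty$ section $w'=\sigma(z)$ of $B$. Then $\bar\partial\sigma$ represents $o$, up to sign. Moving $\sigma(P)$ into the nearby fibres of $\mathcal B$ gives cycles of class $[P]$, whence
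\[
\lim_{s\to0}s^{-2m}\int_{[P]}\Omega_s=\int_Pu\,dz_1\,dz_2\,\bar\partial\sigma_1\,\bar\partial\sigma_2 .
\]
Up to a nonzero constant, this is the square of $o$ under the pairing
\[
H^1(N)\otimes H^1(N)\to H^2(\textstyle\bigwedge^2N)=H^2(\omega_P).
\]
The pairing is perfect by Serre duality, and $h^1(N)=1$. So the limit is nonzero.
\end{proof}

\section{Small contractions of fourfolds}

In this section $n=4$ and $\pi\colon X\to Y$ is a small vanishing contraction. For a component $F$ of $\Exc(\pi)$ we write $\nu\colon P=\PP^2\to F$ for its normalisation (Proposition \ref{surfaces}).

\subsection{Singularities of an exceptional surface}

We first show that $\nu$ cannot glue or fold smooth rational curves.

\begin{lemma}\label{nogluing}
Every smooth rational curve $Z\subset P$ maps birationally onto $\nu(Z)$, and two distinct such curves have distinct images.
\end{lemma}

\begin{proof}
Let $\gamma\colon\PP^1\to Z$ be an isomorphism and let $\mathcal H$ be the germ of $\Hom(\PP^1,\X_C)$ at $\nu\gamma$. The germ of $\Hom(\PP^1,P)$ at $\gamma$ is smooth of dimension at least five, and maps finitely onto a closed subgerm $\mathcal H_1\subset\mathcal H$. Let $S\subset\Exc(\pi)$ be a curve containing $\nu(Z)$ and the non-normal locus of $\Exc(\pi)$. Let $\Sigma\subset\mathcal H_1$ be the set of maps with image in $S$. These come from reparametrisations of $\gamma$, so $\dim\Sigma=3$.

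Take an arc in $\mathcal H$ through a point of $\mathcal H_1\setminus\Sigma$. It is a map from the product of $\PP^1$ with a disc to $\Exc(\pi)$, whose image is not contained in $S$. It lifts to the normalisation, so the arc stays in $\mathcal H_1$. Thus $\mathcal H_1\setminus\Sigma$ is open and closed in $\mathcal H\setminus\Sigma$, and Lemma \ref{basic}(2) gives $\mathcal H=\mathcal H_1$ as sets.

If $Z\to\nu(Z)$ had degree $e\ge2$, deforming this cover would give a subset of $\Sigma$ of dimension $2e+1>3$. If a second curve had the same image, then $\nu\gamma=\nu\gamma'$ for a parametrisation $\gamma'$ of that curve. A general deformation of $\gamma'$ would then give a point of $\mathcal H\setminus\mathcal H_1$.
\end{proof}

\begin{definition}
The \emph{cuspidal plane} is the surface
\[
\Proj\C[x_0,x_1,v^2,v^3]=\{z^2=x^3\}\subset\PP(1,1,2,3).
\]
\end{definition}

The next proof uses Kawamata's method of subadjunction \cite{Kaw98}, for a centre which need not be minimal.

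\begin{proposition}\label{twosurfaces}
Some component $F$ of $\Exc(\pi)$ is isomorphic to $\PP^2$ or to the cuspidal plane.
\end{proposition}

\begin{proof}
In this proof we replace $Y$ by an affine open set containing exactly one point of $\pi(\Exc(\pi))$, and $X$ by its preimage. The base ideal of $\OO_X(-H)$ is then cosupported on $\Exc(\pi)$. Let $\mu\colon W\to X$ be a log resolution of this ideal, obtained by blowing up over $\Exc(\pi)$, with exceptional divisors $G_i$. For suitable $b_i$ and $\delta_i$, the divisor $-\mu^*H-\sum b_iG_i$ is free and $\mu^*H-\sum\delta_iG_i$ is ample. Adding them, we get an ample $\Q$-divisor $-\sum c_iG_i$ with all $c_i>0$.

Write $K_W=\sum k_iG_i$. Let $\lambda$ be the minimum of $(k_i+1)/c_i$ over those $i$ for which $\mu(G_i)$ is a surface. After perturbing the $c_i$, it is attained by a single divisor $G$. Put
\[
F=\mu(G),\qquad B=K_W+\Big\lceil-\lambda\sum c_iG_i\Big\rceil,
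\]
and consider the ideals $\mathcal I=\mu_*\OO_W(B)$ and $\mathcal I'=\mu_*\OO_W(B+G)$ of $\OO_X$. The coefficient of $G$ in $B$ is $-1$, and every other $G_i$ lying over a surface has nonnegative coefficient. So $\mathcal I\subset\mathcal I_F$, and both $\mathcal I_F/\mathcal I$ and $\OO_X/\mathcal I'$ are supported in dimension at most one.

By Kawamata--Viehweg vanishing, $R^i\mu_*\OO_W(B)$, $H^i(X,\mathcal I)$ and $H^i(X,\OO_X)$ vanish for $i>0$. Hence $\OO_X/\mathcal I$ has no higher cohomology, and
\begin{equation}\label{acyclic}
H^1(F,\OO_F)=H^2(F,\OO_F)=0 .
\end{equation}

The map $G\to F$ factors through some $g\colon G\to P$. Let $\mathfrak a=g_*\OO_G(B+G)$. This sheaf is torsion-free and $\nu_*\mathfrak a=\mathcal I'/\mathcal I$. The natural map $\mathcal I'/\mathcal I\to\OO_F$ is generically an isomorphism, hence injective. So $\mathfrak a$ is a nonzero ideal of $\OO_P$ with $\nu_*\mathfrak a\subset\OO_F$. Kawamata--Viehweg vanishing on $G$ gives $H^1(P,\mathfrak a)=H^2(P,\mathfrak a)=0$. The second vanishing shows that the divisorial part of $\mathfrak a$ has degree at most two. The first then shows that $\mathfrak a$ is $\OO_P$, the ideal of a reduced point, or the ideal of a line or conic $Z$. In the first two cases $\OO_F\supset\C+\nu_*\mathfrak a=\nu_*\OO_P$, so $F\cong\PP^2$.

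In the last case, let $\OO_{Z'}=\OO_F/\nu_*\mathfrak a\subset\nu_*\OO_Z$ and
\[
\mathcal Q=\nu_*\OO_P/\OO_F=\nu_*\OO_Z/\OO_{Z'} .
\]
By \eqref{acyclic}, $H^0(\mathcal Q)=H^1(\mathcal Q)=0$. If $\mathcal Q$ has finite support, it is therefore zero and $F\cong\PP^2$. By Lemma \ref{nogluing}, $\nu$ is birational on $Z_{\rm red}$. So the only remaining possibility is that $Z=2\ell_0$ is a double line and that $\OO_{Z'}$ meets the nilradical $\OO_{\ell_0}(-1)$ of $\OO_Z$ trivially. Then $\nu_*\OO_{\ell_0}(-1)\to\mathcal Q$ is injective with cokernel of finite length. Both sheaves have Euler characteristic zero, so the map is an isomorphism.

This means that $\OO_{Z'}$ maps isomorphically onto $\nu_*\OO_{\ell_0}$. In other words, $F$ is obtained from $P$ by pinching along a retraction $2\ell_0\to\ell_0$. Such retractions form a torsor under $H^0(T_{\ell_0}(-1))\cong\C^2$, and they are exactly the projections from the points of $P\setminus\ell_0$. Choose coordinates $(x_0:x_1:v)$ with $\ell_0=\{v=0\}$ and with centre of projection $(0:0:1)$. Then $F$ is the cuspidal plane.
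\end{proof}

\subsection{The scheme of lines}

From now on $F$ is as in Proposition \ref{twosurfaces}, and we set
\[
c=c_2(X)\cdot[F].
\]
Let $T'$ be the saturation of $T_P$ in $\nu^*T_X$, and let $N=\nu^*T_X/T'$. If $F$ is smooth, $N$ is its normal bundle and $c_1(N)=-3$. If $F$ is cuspidal, there are local coordinates along $\ell_0$ in which
\begin{equation}\label{local}
\nu(u,v)=(u,v^2,v^3,0).
\end{equation}
Then $T'$ is the subbundle spanned by $\partial_u$ and $v^{-1}\partial_v$. Since the homogeneous vector field $\partial_v$ is a section of $T_P(-1)$, we get $T'/T_P\cong\OO_{\ell_0}(2)$. So $N$ is locally free with $c_1(N)=-4$.

\begin{lemma}\label{splitting}
We have $\Hom(N,\OO_P(-3))=0$. The restriction of $N$ to a general line is $\OO(-1)\oplus\OO(-2)$ if $F$ is smooth, and $\OO(-2)^{\oplus2}$ if $F$ is cuspidal.
\end{lemma}

\begin{proof}
The Akizuki--Nakano vanishing theorem holds for the pull-back of an ample line bundle by a semismall map \cite[Theorem 2.4.1]{dCM}. Applied to large multiples of $L$, it gives $R^2\pi_*T_X=R^2\pi_*\Omega^3_X=0$. The fibres of $\pi$ have dimension at most two, and the cokernel of $T_X\to\nu_*N$ is supported in dimension at most one. Hence $H^2(P,N)=0$, which is the first claim by Serre duality.

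So every torsion-free quotient of $N$ of rank one has degree at least $-2$. If $N$ is semistable, the Grauert--M\"ulich theorem \cite{OSS} gives the splitting type. Otherwise $F$ is smooth and there is an exact sequence
\begin{equation}\label{unstable}
0\to\OO_P(-1)\to N\to\mathcal I_\xi(-2)\to0
\end{equation}
with $\xi$ finite. We restrict it to a line which misses $\xi$.
\end{proof}

Let $\Lambda$ be the dual plane of $P$, and let $p\colon I\to P$ and $q\colon I\to\Lambda$ be the projections of the incidence variety. Resolving $\OO_I$ on $P\times\Lambda$ shows that, for a vector bundle $\mathcal G$ on $P$,
\begin{equation}\label{grr}
\deg\det Rq_*p^*\mathcal G=\chi(\mathcal G(-1))=\mathrm{ch}_2(\mathcal G)+\tfrac12c_1(\mathcal G).
\end{equation}

Remove from $\Lambda$ the line $\ell_0$, if $F$ is cuspidal, and the finitely many lines which map into other components of $\Exc(\pi)$. Call the result $\Lambda^\circ$. By Lemma \ref{basic}(2), all small deformations in $\X_C$ of a line in $\Lambda^\circ$ are again lines of $P$. Moreover $\nu$ is an immersion at a general point of each of these lines. Hence $\Lambda^\circ$ is the reduction of an open subspace $M$ of the moduli space of genus zero stable maps to $\X_C$. Let $\mathcal N$ be the nilradical of $\OO_M$. It contains $s$, and $M_0=\{s=0\}\subset M$ parametrises maps to $X$.

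\begin{lemma}\label{socle}
The space $M$ is a local complete intersection, and the annihilator $\mathcal S\subset\OO_M$ of $\mathcal N$ is isomorphic to $\OO_{\Lambda^\circ}(-c-3)$.
\end{lemma}

\begin{proof}
The expected dimension of $M$ is $\dim\X_C-3=2$, which is its dimension. So $M$ is a local complete intersection and the standard obstruction theory \cite{BF} is its cotangent complex. Therefore
\[
\omega_M^{-1}|_{\Lambda^\circ}\cong\det Rq_*p^*\nu^*T_{\X_C}\otimes(\det Rq_*T_{I/\Lambda})^{-1}.
\]
The same formula with $T_P$ in place of $\nu^*T_{\X_C}$ gives $\omega_\Lambda^{-1}$. By duality, $\mathcal S=\mathcal{H}om(\OO_{\Lambda^\circ},\OO_M)\cong\omega_{\Lambda^\circ}\otimes\omega_M^{-1}$. By \eqref{grr}, its degree is
\[
\chi(\nu^*T_{\X_C}(-1))-\chi(T_P(-1))=-c-3.\qedhere
\]
\end{proof}

Let $j\ge0$ be the largest integer with $s^j\neq0$ in $\OO_M$. We will use $s^j$ to bound the degree of $\mathcal S$ from below. As $M$ has no embedded points, the vanishing of an ideal of $\OO_M$ can be checked at the generic point.

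\begin{proposition}\label{nocusp}
The surface $F$ is not the cuspidal plane.
\end{proposition}

\begin{proof}
Suppose it is. Then $F$ is a sextic in the smooth locus of $\PP(1,1,2,3)$. Its virtual tangent bundle has total Chern class
\[
\frac{(1+h)^2(1+2h)(1+3h)}{1+6h}=1+h+11h^2,
\]
where $h^2$ has degree one. So the normal bundle $N_{F/X}$ has first Chern class $-h$, and $[F]^2=c_2(N_{F/X})=c-10$. The class $[F]$ is nonzero, of type $(2,2)$ and primitive for $L$. Since $Q_L$ is a polarisation, $[F]^2>0$. Thus $c\ge11$. We will show that $c\le-1$.

Let $\ell$ be a general line. By Lemma \ref{splitting}, the tangent space of $M_0$ at $\ell$ is $H^0(T'|_\ell/T_\ell)$, of dimension three. We claim that a tangent vector which is not tangent to $\Lambda$ is obstructed at second order.

In the coordinates \eqref{local}, parametrise $\ell$ by $u=v=\zeta$. The tangent vector comes from a section $\alpha\partial_u+\beta\partial_v$ of $T'|_\ell$, where $\alpha$ is regular at $\zeta=0$ and $\beta$ has a simple pole there. On the affine curve $\ell\setminus\ell_0$ it extends to a second order deformation inside $P$, which near $\zeta=0$ reads
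\[
u=\zeta+\epsilon\alpha+\epsilon^2\alpha_2,\qquad v=\zeta+\epsilon\beta+\epsilon^2\beta_2 .
\]
The obstruction in $H^1(\ell,\nu^*T_X)$ is represented by the polar part of the coefficient of $\epsilon^2$ in $(u,v^2,v^3,0)$. This coefficient is
\[
(\alpha_2,\ \beta^2+2\zeta\beta_2,\ 3\zeta\beta^2+3\zeta^2\beta_2,\ 0).
\]
Modulo $T'$, which is spanned by $(1,0,0,0)$ and $(0,2,3\zeta,0)$, it equals $(0,0,\frac32\zeta\beta^2,0)$ and has a simple pole. As $H^0(N|_\ell(1))=0$, a simple pole defines a nonzero class in $H^1(N|_\ell)$. This proves the claim.

It follows that $\mathcal N^2\subset(s)$ at the generic point, so $s^j\mathcal N^2=0$. If $s^j\mathcal N=0$, then $s^j$ is a nonzero section of $\mathcal S$ and $c\le-3$. Otherwise, multiplication by $s^j$ gives a nonzero map
\[
\mathcal C=\mathcal N/(\mathcal N^2,s)\longrightarrow\mathcal S ,
\]
where $\mathcal C$ is the conormal sheaf of $\Lambda^\circ$ in $M_0$, of rank one. As $\Lambda^\circ$ is smooth, its conormal sequence is locally split. Hence on $\Lambda^\circ$
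\[
\mathcal C^\vee\cong q_*(p^*\nu^*T_X/T_{I/\Lambda})\big/T_\Lambda\cong q_*p^*(\nu^*T_X/T_P).
\]
Now $q_*p^*N=0$ by Lemma \ref{splitting}, so $\mathcal C^\vee\cong q_*p^*\OO_{\ell_0}(2)\cong\OO_{\Lambda^\circ}(2)$. Thus $\mathcal S(2)$ has a nonzero section, and $c\le-1$ by Lemma \ref{socle}. This is a contradiction.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{mukai}]
By Propositions \ref{twosurfaces} and \ref{nocusp}, $\pi$ contracts a smooth plane $F=P$. Its normal bundle $N$ has $c_2(N)=c+6$. The tangent space of $M_0$ at a line $\ell$ has dimension $2+h^0(N|_\ell)$. By Lemma \ref{splitting}, $M_0$ is generically reduced, so $\mathcal N=(s)$ at the generic point. Hence $s^j$ is a nonzero section of $\mathcal S$, and Lemma \ref{socle} gives $c_2(N)\le3$.

Lemma \ref{splitting} also gives $H^0(N)=H^2(N)=0$, so $h^1(N)=c_2(N)-2$ by Riemann--Roch. The plane does not deform to the nearby fibres, so $H^1(N)\neq0$. Therefore $c_2(N)=3$. In particular $\mathcal S$ is trivial and $s^j$ generates it everywhere.

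Let $A$ be the completed local ring of $M$ at any $\ell\in\Lambda^\circ$. Choose a power series subring $A_0\subset A$ mapping isomorphically onto $A_{\rm red}$, with maximal ideal $\mathfrak m$. As $A$ is Cohen--Macaulay of generic length $j+1$, it is a free $A_0$-module of rank $j+1$. As $A$ is Gorenstein, $A\cong\Hom_{A_0}(A,A_0)$. Under this isomorphism the annihilator of the nilradical corresponds to $\Hom_{A_0}(A_{\rm red},A_0)$, which is a direct summand over $A_0$. So its generator $s^j$ is nonzero in $A/\mathfrak mA$. Then $1,s,\dots,s^j$ is a basis of $A/\mathfrak mA$, and $A/sA\cong A_0$. We conclude that $M_0$ is smooth, so $H^0(N|_\ell)=0$ for all $\ell\in\Lambda^\circ$.

If $N$ were not stable, it would fit in a sequence \eqref{unstable} with $\xi$ a single point. Then $N$ would have a section on every line through $\xi$, which we have just excluded. So $N$ is stable with $c_1=-3$ and $c_2=3$. The only such bundle on $\PP^2$ is $\Omega^1_{\PP^2}$ \cite{OSS}.
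\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t\in J$. By Proposition \ref{surfaces} and Theorem \ref{mukai}, a vanishing contraction of $X_t$ either is divisorial or contracts a Mukai plane. By Propositions \ref{divisorial} and \ref{planes}, $J$ lies in a proper Zariski closed subset of $T$. This subset contains only finitely many divisors, and $J$ is a union of divisors by Proposition \ref{purity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For the first statement, write $J$ as a finite union of smooth locally closed subvarieties and use induction on $\dim T$.

For the second, spread out the given manifold to a family over a smooth variety $T$ defined over $\overline\Q$, in which it is the fibre over a point that is generic over $\overline\Q$. By Theorem \ref{main} the jumping locus is a proper closed subset. It is invariant under $\mathrm{Aut}(\C/\overline\Q)$, hence defined over $\overline\Q$. Its complement therefore contains the given point as well as a point of $T(\overline\Q)$.
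\end{proof}

\end{document}
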